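\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=30truemm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\lev}{\mathrm{lev}}
\newcommand{\ep}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\title[Newform types for quasi-split groups]{Newform types for quasi-split groups\\ over a non-archimedean local field}
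\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Local newforms are known for general linear groups and for several classical groups.
We construct a counterpart for every quasi-split group over a $p$-adic field, with no restriction on $p$.
To each generic Bernstein component we attach a representation of a compact open subgroup
which occurs once in every generic member of the component, and in no other irreducible representation.
Its level is as small as possible, and its Hecke algebra is the Bernstein center of the component.
The proof rests on a splitting theorem for compactly induced representations of arbitrary reductive groups,
which also applies to non-generic representations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
A local newform is singled out by a compact open subgroup.
It occurs with multiplicity one, its level is minimal, and this level records the ramification of the representation.
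The theory goes back to Atkin--Lehner \cite{AL} and Casselman \cite{C} for $\mathrm{GL}_2$.
For $\mathrm{GL}_n$, generic representations were treated by Jacquet--Piatetski-Shapiro--Shalika \cite{JPSS},
and all irreducible representations by Atobe--Kondo--Yasuda \cite{AKY}.
For some other classical groups, see \cite{RS, AOY, Ch}.
The subgroups in these works are defined by lattices in the standard representation,
and so they are not available for a general reductive group.

One can ask instead for a distinguished irreducible representation of a compact open subgroup,
like the newform $K$-type of Humphries \cite{Hu} in the archimedean case.
It should occur with multiplicity one, be as small as possible, and determine the Bernstein component.
Results in this direction were obtained
\begin{itemize}
\item for $\mathrm{GL}_n$ by Schneider--Zink \cite{SZ};
\item for the Iwahori component of a split group by Chan--Savin \cite{CS};
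\item for principal series components of split groups, under conditions on $p$, by Mishra--Pattanayak \cite{MiP}.
\end{itemize}
The closest work is the recent preprint \cite{GG}, which reduces Gelfand--Graev representations to depth zero.
It assumes that the group splits over a tame extension, and that $p$ is odd and prime to the order of the absolute Weyl group.

For general groups and general $p$, two of the requirements were known separately.
The characters of Rodier \cite{Ro}, M{\oe}glin--Waldspurger \cite{MW} and Varma \cite{Va} have multiplicity one,
but they have very large level and do not determine the component.
On the other hand, after \cite{BK, MS, F} and many other works,
the recent preprint \cite{Ty} constructs a type for every Bernstein component.
A type determines the component, but in general it neither has multiplicity one nor detects genericity.

In this paper we meet all the requirements at once, for all quasi-split groups and all $p$.

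\subsection{Main results}
Let $F$ be a non-archimedean local field, and let $G$ be the group of $F$-points of a connected reductive group.
By a \emph{pair} $(K,\rho)$ we mean a compact open subgroup $K$ of $G$ together with an irreducible representation $\rho$ of $K$.
For $\pi \in \Irr(G)$, put
\[
m(\pi,\rho) = \dim \Hom_K(\rho,\pi), \qquad \lev(\rho) = \frac{\dim \rho}{\vol(K)}.
\]
We call $\lev(\rho)$ the \emph{level} of the pair.
For trivial $\rho$, it is proportional to the index of $K$ in a fixed larger compact group.
The Hecke algebra of the pair is $\HH(G,\rho) = \End_G(\ind_K^G\rho)$.

Let $\s$ be a Bernstein component, with center $\ZZ_\s$.
A pair is \emph{$\s$-typical} if every irreducible representation containing it lies in $\s$.
When $G$ is quasi-split, we fix a non-degenerate character $\psi$ of the unipotent radical $U$ of a Borel subgroup.
We write $\Gamma_\s$ for the $\s$-component of the Gelfand--Graev representation $\Gamma = \ind_U^G\psi$.

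\begin{thm}\label{main}
Suppose that $F$ has characteristic zero and that $G$ is quasi-split.
Let $\s$ be a Bernstein component containing a $\psi$-generic representation.
Then there is a pair $(K_\s,\rho_\s)$ such that
\[
\Gamma_\s \cong \ind_{K_\s}^G \rho_\s.
\]
It has the following properties.
\begin{enumerate}
\item For every $\pi \in \Irr(G)$,
\[
m(\pi,\rho_\s) =
\begin{cases}
1 & \text{if $\pi$ is $\psi$-generic and lies in $\s$},\\
0 & \text{otherwise}.
\end{cases}
\]
\item The level of $\rho_\s$ is the Plancherel measure of the set of tempered $\psi$-generic representations in $\s$.
No pair of smaller level occurs in all of these representations.
\item The natural map $\ZZ_\s \to \HH(G,\rho_\s)$ is an isomorphism.
\end{enumerate}
\end{thm}

We call $(K_\s,\rho_\s)$ a \emph{newform type}.
Part (3) is a Satake isomorphism for every generic component.
For the Iwahori component of a split group and a suitable $\psi$,
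one can take the Steinberg representation of a hyperspecial subgroup \cite{CS}.

Theorem \ref{main} is deduced from the following result, in which $G$ and $F$ are arbitrary.

\begin{thm}[Theorems \ref{split}, \ref{typical}]\label{main2}
For every pair $(K,\rho)$ there are finitely many pairs $(K_i,\rho_i)$, each typical for some Bernstein component, such that
\[
\ind_K^G \rho \cong \bigoplus_i \ind_{K_i}^G \rho_i.
\]
\end{thm}

In particular, any pair which occurs once in $\pi$ can be replaced by a typical pair which occurs once in $\pi$.
This applies, for example, to the newforms of \cite{AKY}.
Theorem \ref{nongeneric} below gives a version of Theorem \ref{main} (1) for non-generic representations of any $G$.

Our results differ from the classical theory in two ways.
The representation $\rho_\s$ is usually not a character, so that the newforms make up an irreducible $K_\s$-module rather than a line.
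Also, the level is expressed by the Plancherel measure, and we do not compare it with an Artin conductor.

The proof of Theorem \ref{main} has three steps.
\begin{description}
\item[Step 1] Write every compactly induced representation as a sum of representations induced from \emph{stable} pairs.
\item[Step 2] Show that a stable pair is typical.
\item[Step 3] Realize $\Gamma_\s$ as the $\s$-component of a compactly induced representation.
\end{description}

\subsection{Stable pairs}
To a representation of the stabilizer of a point $x$ of the building, and to each depth $t>0$,
we attach the set of directions at $x$ whose unipotent radical has a nonzero fixed vector at depth $t$.
The pair is stable if each of these sets contains an antipode of each of its points.
This is the \emph{opposition} condition of \cite{Ty} (see also \cite{HA}), and the idea of using it belongs to that work.
Section \ref{sec.directions} develops this idea and may overlap with those preprints.
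We use none of their results, and we prove everything that we need.

Step 1 is a descent which does not change the induced representation.
At the largest depth where opposition fails, the set of directions is convex.
The center theorem for spherical buildings then gives a direction in which $x$ can be moved.
At the top depth, this resembles the use of unstable characters by Moy--Prasad \cite{MP}.

\subsection{Bernstein idempotents and Whittaker models}
For Step 2, we apply a Bernstein idempotent to a vector supported at $x$, and we look at a farthest point of the support of the result.
If this point is not $x$, stability makes it visible in a Jacquet module.
This is impossible because Bernstein components are invariant under unramified twists.

Step 3 makes the theorem of Rodier, M{\oe}glin--Waldspurger and Varma uniform on a component.
Theorem \ref{main} then follows, since $\Gamma_\s$ is indecomposable by Bushnell--Henniart \cite{BH}.

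\subsection{Organization}
Section \ref{sec.statements} defines stable pairs and states the remaining results.
Section \ref{sec.buildings} collects facts on buildings, and Section \ref{sec.directions} studies the sets of directions.
The three steps occupy Sections \ref{sec.split}, \ref{sec.typical} and \ref{sec.newforms}.

\subsection*{Notation}
Representations are smooth and complex, and $\ind$ denotes compact induction.
The contragredient of $\pi$ is $\pi^\vee$.
Representations of compact groups are given invariant inner products.
We fix a Haar measure on $G$, and write $G^1$ for the common kernel of the unramified characters.

Let $\BB$ be the reduced Bruhat--Tits building of $G$, and $\partial\BB$ its boundary at infinity.
For $x \in \BB$, let $K_x$ be the stabilizer of $x$ in $G^1$.
It is compact and open, and every compact subgroup lies in some $K_x$.
Let $G_{x,t}$ be the Moy--Prasad subgroups, and put $N_x = G_{x,0+}$.
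Throughout, $t+$ means $t+\ep$ with $\ep>0$ sufficiently small.

For $\xi \in \partial\BB$, let $P_\xi$ be the parabolic subgroup fixing $\xi$, and $U_\xi$ its unipotent radical.
For $t>0$ we put
\[
U_\xi(x,t) = U_\xi \cap G_{x,t}.
\]
We write $\Delta_x$ for the space of directions at $x$, and $[\xi] \in \Delta_x$ for the direction of the ray from $x$ to $\xi$.

\section{Statements of the main results}\label{sec.statements}

\subsection{Stable pairs}
The map $\xi \mapsto [\xi]$ identifies $N_x \backslash \partial\BB$ with $\Delta_x$.
Hence, for $\tau \in \Irr(N_x)$ and $t>0$, we can define
\[
\Sigma_t(x,\tau) = \{ [\xi] \in \Delta_x \mid \tau^{U_\xi(x,t)} \neq 0 \}.
\]
These sets increase with $t$, and they equal $\Delta_x$ for large $t$.
As a function of $t$, the set $\Sigma_t(x,\tau)$ is left continuous and has finitely many jumps.

Two points of $\Delta_x$ are \emph{antipodes} if their distance is $\pi$.
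A subset is \emph{complete} if it contains an antipode of each of its points.
In particular, the empty set is complete.

\begin{defi}
Let $s(x,\tau)$ be the largest $t>0$ for which $\Sigma_t(x,\tau)$ is not complete, and put $s(x,\tau)=0$ if there is no such $t$.
For $\rho \in \Irr(K_x)$, put $s(x,\rho) = s(x,\tau)$, where $\tau$ is any irreducible constituent of $\rho|_{N_x}$.
We call $(x,\tau)$ or $(x,\rho)$ \emph{stable} if this number is zero.
\end{defi}

The constituents of $\rho|_{N_x}$ are $K_x$-conjugate, so $s(x,\rho)$ is well defined.

\begin{ex}
If $\rho$ is trivial on $N_x$, then all the sets $\Sigma_t$ equal $\Delta_x$.
Thus pairs of depth zero are stable.
\end{ex}

\subsection{Main results}
Write $I(x,\rho) = \ind_{K_x}^G\rho$.
The next two theorems together give Theorem \ref{main2}.

\begin{thm}\label{split}
For every pair $(K,\rho)$, the representation $\ind_K^G\rho$ is a finite direct sum of representations $I(x_i,\rho_i)$ with $(x_i,\rho_i)$ stable.
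\end{thm}

\begin{thm}\label{typical}
If $(x,\rho)$ is stable, then $I(x,\rho)$ lies in a single Bernstein component.
\end{thm}

Suppose now that $F$ has characteristic zero.
For a nilpotent $G$-orbit $\OO$ in the Lie algebra,
let $\Wh_\OO(\pi)$ be the degenerate Whittaker space of \cite{MW} attached to an $\mathfrak{sl}_2$-triple for $\OO$.
We say that $\pi$ has \emph{no model above $\OO$} if $\Wh_{\OO'}(\pi)=0$ for every orbit $\OO' \neq \OO$ whose closure contains $\OO$.
Every irreducible $\pi$ has an orbit $\OO$ with this property and with $\Wh_\OO(\pi) \neq 0$.

\begin{thm}\label{nongeneric}
Let $F$ have characteristic zero, and let $G$, $\s$ and $\OO$ be arbitrary.
There are finitely many $\s$-typical pairs $(K_i,\rho_i)$ such that
\[
\sum_i m(\pi,\rho_i) = \dim \Wh_\OO(\pi)
\]
for every irreducible $\pi$ in $\s$ with no model above $\OO$.
In particular, if $\Wh_\OO(\pi)$ is one-dimensional for such a $\pi$, then $\pi$ contains exactly one of these pairs, with multiplicity one.
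\end{thm}

\section{Preliminaries on buildings}\label{sec.buildings}

\subsection{Unipotent subgroups and directions}\label{sec.facts}
We recall standard facts from \cite{BT, KP, KL}.
Fix an apartment containing $x$ and having $\xi$ in its boundary.
Then $U_\xi(x,t)$ is generated by the groups attached to those affine roots $a$ for which $a(x) \geq t$ and the gradient of $a$ is positive on $\xi$.
Thus $U_\xi(x,t)$ grows as $x$ moves toward $\xi$.
We use only these groups and $N_x$, so the choice of a filtration on wild tori plays no role.

Write $\xi \leq \zeta$ if $P_\zeta \subset P_\xi$.
We say that $\xi$ and $\xi'$ are \emph{opposite at $x$} if they are the ends of a line through $x$.
This holds if and only if $[\xi]$ and $[\xi']$ are antipodes.
In that case put $M = P_\xi \cap P_{\xi'}$, and for $\zeta \geq \xi$ put $R_\zeta(t) = M \cap U_\zeta(x,t)$.
We have the following.
\begin{itemize}
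\item[(B1)] $[P_\xi \cap N_x,\, U_\xi(x,t)] \subset U_\xi(x,t+)$.
\item[(B2)] $N_x = U_{\xi'}(x,0+)\,(M \cap N_x)\,U_\xi(x,0+)$, with the factors in any order.
\item[(B3)] $U_\zeta(x,t) = U_\xi(x,t) R_\zeta(t)$, and there is $\zeta' \geq \xi'$ with $U_{\zeta'}(x,t) = U_{\xi'}(x,t)R_\zeta(t)$.
If $\zeta \neq \xi$, one can take $[\zeta']$ on the geodesic from $[\zeta]$ to $[\xi']$, which has length less than $\pi$.
\item[(B4)] The groups $M \cap N_x$ and $R_\zeta(t)$ do not change when $x$ moves along the line.
\item[(B5)] Suppose that $y$ is on the ray from $x$ to $\xi$, and that $x$ is in the closure of the facet of $y$.
Then $N_x$ is normal in $N_y = N_x U_\xi(y,0+)$, and $U_{\xi'}(y,0+) = U_{\xi'}(x,0+)$.
\end{itemize}

We regard $\Delta_x$ as a spherical building modelled on the full finite Weyl group of $G$.
It need not be thick.
The group $K_x$ acts on it preserving types, and every geodesic in it comes from an apartment of $\BB$ containing $x$.
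Each $\Sigma_t(x,\tau)$ is a subcomplex, by (B3).

By the \emph{link} of a point we mean the link of the simplex containing it in its interior.
The link of $[\xi]$ in $\Delta_x$ is the space of directions of the reduced building of $M$ at the image of $x$.
Its simplices are the $(M \cap N_x)$-conjugacy classes of the groups $P_\zeta \subsetneq P_\xi$.
It does not change when $x$ moves along the line.

\subsection{Convex subcomplexes}
A subset of a spherical building is \emph{convex} if it contains the geodesic between any two of its points which are not antipodes.
Links in a convex subcomplex are convex.
We use the center theorem of M\"uhlherr--Tits, Leeb--Ramos-Cuevas and Ramos-Cuevas.

\begin{thm}[\cite{MT, LR, RC}]\label{center}
Let $\Sigma$ be a convex subcomplex of a spherical building with no factor of type $H_4$.
If $\Sigma$ is not complete, then the automorphisms of the building which preserve $\Sigma$ have a common fixed point in $\Sigma$.
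\end{thm}

\begin{lem}\label{geom}
Let $\Sigma$ be a convex subcomplex of $\Delta_x$.
\begin{enumerate}
\item If $\Sigma$ is complete, every non-trivial geodesic in $\Sigma$ extends to a geodesic of length $\pi$ in $\Sigma$ with the same initial point.
\item Suppose that $a \in \Sigma$ has an antipode in $\Sigma$.
Then $\Sigma$ is complete if and only if the link of $a$ in $\Sigma$ is complete.
\item Suppose that $\Sigma$ is not complete and is preserved by a subgroup $H \subset K_x$.
Then $H$ fixes a point of $\Sigma$ which has no antipode in $\Sigma$.
\end{enumerate}
\end{lem}
\begin{proof}
We use two standard facts.
A local geodesic of length at most $\pi$ is a geodesic.
If $c$ and $c'$ are antipodes, then every point which shares a chamber with $c$ lies on a geodesic from $c$ to $c'$.

For (1), let $[a,b]$ be the geodesic.
Take $c \neq b$ on it, sharing a chamber with $b$, and take an antipode $c' \in \Sigma$ of $c$.
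Then $[a,b] \cup [b,c']$ is a local geodesic in $\Sigma$ of length at least $\pi$.

For (2), note that the space of directions of $\Sigma$ at $a$ is the join of a sphere and the link.
So it is complete if and only if the link is.
If $\Sigma$ is complete, then by (1) short geodesics arriving at $a$ extend beyond $a$, and this space is complete.
Conversely, suppose that this space is complete, and let $a' \in \Sigma$ be an antipode of $a$.
Let $b \in \Sigma$ be neither $a$ nor an antipode of $a$.
The geodesic $[b,a]$ can be continued beyond $a$ in $\Sigma$, and then on to $a'$.
This is a local geodesic in $\Sigma$ of length greater than $\pi$, so it contains an antipode of $b$.

For (3), Theorem \ref{center} shows that $H$ fixes a simplex of $\Sigma$.
Take an interior point $a$ of a maximal such simplex.
If $a$ had an antipode in $\Sigma$, its link would be incomplete by (2).
Theorem \ref{center}, applied to the link, would give a larger fixed simplex.
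\end{proof}

\section{The sets of directions}\label{sec.directions}

\subsection{Convexity}
In this subsection we fix $x$ and $\tau \in \Irr(N_x)$, and write $\Sigma_t = \Sigma_t(x,\tau)$.

\begin{lem}\label{AB}
Let $\xi,\xi'$ be opposite at $x$.
Let $Y$ and $Z$ be nonzero subspaces of $\tau$ which are invariant under $P_\xi \cap N_x$ and $U_{\xi'}(x,0+)$, respectively.
Then $Y$ and $Z$ are not orthogonal.
\end{lem}
\begin{proof}
By (B2) and irreducibility, the translates of $Y$ under $U_{\xi'}(x,0+)$ span $\tau$.
If $Y$ were orthogonal to $Z$, so would be all these translates.
\end{proof}

\begin{lem}\label{transport}
Let $\xi \leq \zeta$, and let $Y \subset \tau^{U_\xi(x,t)}$ be a nonzero $(P_\xi \cap N_x)$-invariant subspace.
Then $Y^{U_\zeta(x,t)} \neq 0$ in each of the following cases.
\begin{enumerate}
\item For some $\xi'$ opposite to $\xi$ at $x$, the group $U_{\xi'}(x,t+)R_\zeta(t)$ fixes a nonzero vector of $\tau$.
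\item The set $\Sigma_t$ is convex, and it contains $[\zeta]$ and an antipode of $[\xi]$.
\end{enumerate}
\end{lem}
\begin{proof}
In case (1), let $Z$ be the space of vectors fixed by $U_{\xi'}(x,t+)R_\zeta(t)$.
By (B1), applied to the point $\zeta'$ of (B3), this group is normalized by $U_{\xi'}(x,0+)$.
Hence $Y$ is not orthogonal to $Z$, by Lemma \ref{AB}.
So averaging over $R_\zeta(t)$ does not kill $Y$, and (B3) gives the claim.

In case (2), we may assume that $\zeta \neq \xi$.
Let $[\xi']$ be the antipode.
Then $[\zeta'] \in \Sigma_t$ by convexity, so we are in case (1).
\end{proof}

\begin{prop}\label{convex}
The set $\Sigma_t$ is convex for every $t>0$ with $t \geq s(x,\tau)$.
\end{prop}
\begin{proof}
We use descending induction over the jumps.
Thus we may assume that $\Sigma_{t+}$ is convex and complete.
Let $a,b \in \Sigma_t$ have distance $\theta_0$ with $0<\theta_0<\pi$.
Since $\Sigma_t$ is closed, it suffices to show that it contains a non-trivial initial segment of every such geodesic $[a,b]$.

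By Lemma \ref{geom} (1), we can extend $[a,b]$ to a geodesic of length $\pi$ in $\Sigma_{t+}$.
Lift it to a half circle $(\xi_\theta)_{0 \leq \theta \leq \pi}$ in the boundary of an apartment containing $x$.
Put $R = R_{\xi_\ep}(t)$ for small $\ep>0$, formed with respect to the opposite points $\xi_0$ and $\xi_\pi$.
The roots occurring in $R$ vanish on $\xi_0$ and are positive on $\xi_\ep$.
Hence
\[
R \subset U_{\xi_\theta}(x,t) \qquad (0<\theta<\pi).
\]
Let $Y_\theta$ be the space of vectors fixed by $U_{\xi_\theta}(x,t+)R$.
It is invariant under $P_{\xi_\theta} \cap N_x$, by (B1).

We claim that $Y_\theta \neq 0$ for $\theta_0 \leq \theta < \pi$.
This holds for $\theta_0$, because $b \in \Sigma_t$.
The group $U_{\xi_\theta}$ is locally constant outside finitely many values of $\theta$,
and at those values it is contained in the neighbouring groups.
So it is enough to pass from $\theta$ to $\theta+\ep$.
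Since $\Sigma_{t+}$ is convex and complete and contains $[\xi_{\theta+\ep}]$,
Lemma \ref{transport} (2) applies to $Y_\theta$ at depth $t+$.
It gives $Y_{\theta+\ep} \neq 0$, and the claim follows.

Taking $\theta$ close to $\pi$, we find a nonzero vector fixed by $U_{\xi_\pi}(x,t+)R$.
Now Lemma \ref{transport} (1), applied to $Y = \tau^{U_{\xi_0}(x,t)}$, shows that $[\xi_\ep] \in \Sigma_t$.
\end{proof}

\subsection{Intertwining}
Let $x \neq y$, $\tau \in \Irr(N_x)$ and $\tau' \in \Irr(N_y)$.
We say that $\tau$ and $\tau'$ \emph{intertwine} if $\Hom_{N_x \cap N_y}(\tau,\tau') \neq 0$.
Let $\delta$ be the least positive value of a root on $y-x$, computed in an apartment containing both points.

\begin{lem}\label{step}
Suppose that $\tau$ and $\tau'$ intertwine, and that the ray from $x$ to $\xi$ passes through $y$.
If $[\xi] \in \Sigma_t(y,\tau')$, then $[\xi] \in \Sigma_{t'}(x,\tau)$ for every $t'>0$ with $t' \geq t-\delta$.
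\end{lem}
\begin{proof}
Extend the ray to a line, with other end $\xi'$.
By (B2) and (B4), we have $P_{\xi'} \cap N_y \subset N_x$.
So the image $Y \subset \tau'$ of a nonzero intertwining map is invariant under $P_{\xi'} \cap N_y$.
By Lemma \ref{AB}, it is not orthogonal to $(\tau')^{U_\xi(y,t)}$.
Since $U_\xi(x,t') \subset U_\xi(y,t) \cap N_x$, the space $Y$ has a nonzero $U_\xi(x,t')$-fixed vector.
Hence so does $\tau$.
\end{proof}

\begin{prop}\label{pingpong}
Suppose that $\tau$ and $\tau'$ intertwine, and let $t_0 = \max\{s(x,\tau), s(y,\tau')\}$.
For every $t>t_0$, the set $\Sigma_t(x,\tau)$ contains the direction of $y$, and $\Sigma_t(y,\tau')$ contains the direction of $x$.
\end{prop}
\begin{proof}
Both assertions hold for large $t$.
Suppose that they hold for some $t>t_0$.
Then the direction of $x$ has an antipode $[\xi]$ in $\Sigma_t(y,\tau')$, and the ray from $x$ to $\xi$ passes through $y$.
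By Lemma \ref{step} and symmetry, both assertions hold for all positive $t' \geq t-\delta$.
Now iterate.
\end{proof}

\subsection{Comparison of neighbouring points}

\begin{prop}\label{compare}
Let $y \neq x$ lie on the ray from $x$ to $\xi$, and suppose that $x$ is in the closure of the facet of $y$.
Let $\tau' \in \Irr(N_y)$, and let $\tau$ be an irreducible constituent of $\tau'|_{N_x}$.
\begin{enumerate}
\item If $[\xi] \in \Sigma_t(y,\tau')$, then $[\xi] \in \Sigma_t(x,\tau)$.
\item Let $t_0 \geq 0$.
Suppose that for every $t>t_0$, each of $\Sigma_t(x,\tau)$ and $\Sigma_t(y,\tau')$ contains $[\xi]$ and an antipode of $[\xi]$.
Then $s(x,\tau) \leq t_0$ if and only if $s(y,\tau') \leq t_0$.
\end{enumerate}
\end{prop}
\begin{proof}
Extend the ray to a line, and use the notation of Section \ref{sec.facts}.
Let $\mathrm{pr} \colon \tau' \to \tau$ be an $N_x$-equivariant surjection.
Suppose that $Y' = (\tau')^{U_\xi(y,t)}$ is nonzero.
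It is invariant under $U_\xi(y,0+)$, so its $N_x$-translates span $\tau'$ by (B5).
Hence $\mathrm{pr}(Y')$ is a nonzero subspace of $\tau^{U_\xi(x,t)}$.
This proves (1).
It also shows that $Y'$ and $\tau^{U_\xi(x,t)}$ have a common irreducible constituent $Y_0$ for the group $M \cap N_x = M \cap N_y$.

Suppose that (2) fails, and let $t>t_0$ be the larger of $s(x,\tau)$ and $s(y,\tau')$.
Then $\Sigma_t(x,\tau)$ and $\Sigma_t(y,\tau')$ are convex by Proposition \ref{convex}, and exactly one of them is complete.
We claim that for $\zeta \geq \xi$,
\begin{equation}\label{link}
[\zeta] \in \Sigma_t(x,\tau) \iff Y_0^{R_\zeta(t)} \neq 0.
\end{equation}
The implication from right to left follows from (B3).
For the converse, let $Y$ be the sum of the spaces $uY_0$ with $u \in U_\xi(x,0+)$.
It is invariant under $P_\xi \cap N_x$, so $Y^{R_\zeta(t)} \neq 0$ by Lemma \ref{transport} (2).
The commutators of $u$ with $R_\zeta(t)$ lie in $U_\xi(x,t+)$, which acts trivially on $Y$.
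Thus $uY_0 \cong Y_0$ as representations of $R_\zeta(t)$, and \eqref{link} follows.

The same argument applies at $y$, and by (B4) the right-hand side of \eqref{link} is the same there.
So $[\xi]$ has the same link in $\Sigma_t(x,\tau)$ and in $\Sigma_t(y,\tau')$.
This contradicts Lemma \ref{geom} (2).
\end{proof}

\section{Proof of Theorem \ref{split}}\label{sec.split}
We use two moves.
The first decreases $s(x,\rho)$ and preserves $I(x,\rho)$.
The second splits $I(x,\rho)$ and returns to a discrete set of points.

\subsection{Moving toward a center}

\begin{lem}\label{move1}
Let $\rho \in \Irr(K_x)$ with $s(x,\rho)>0$.
There are $y \in \BB$ and $\rho' \in \Irr(K_y)$ with $I(y,\rho') \cong I(x,\rho)$ and $s(y,\rho') < s(x,\rho)$.
\end{lem}
\begin{proof}
Put $s = s(x,\rho)$.
Let $\tau$ be a constituent of $\rho|_{N_x}$, and let $H \subset K_x$ be the stabilizer of its isomorphism class.
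By Proposition \ref{convex} and Lemma \ref{geom} (3),
the group $H$ fixes a point $[\xi] \in \Sigma_s(x,\tau)$ which has no antipode in $\Sigma_s(x,\tau)$.
Choose an antipode $[\xi'] \in \Sigma_{s+}(x,\tau)$ of $[\xi]$.
Take $y \neq x$ on the ray from $x$ to $\xi$, sufficiently close to $x$.
Then $H \subset K_y \subset K_x$, and
\begin{equation}\label{near}
U_\xi(y,s) = U_\xi(x,s), \qquad U_{\xi'}(y,s) = U_{\xi'}(x,s+).
\end{equation}

By Clifford theory, $\rho$ is induced from the representation of $H$ on its $\tau$-isotypic part.
Let $\rho'$ be the induction of that representation to $K_y$.
Then $\rho'$ is irreducible and $I(y,\rho') \cong I(x,\rho)$.
Let $\tau'$ be a constituent of $\rho'|_{N_y}$ which contains $\tau$.
By \eqref{near}, both $[\xi]$ and $[\xi']$ lie in $\Sigma_s(y,\tau')$.
Hence Proposition \ref{compare} (2) gives $s(y,\rho') \leq s$.

Let $n(x)$ be the number of affine roots of an apartment through $x$ which take the value $s$ at $x$.
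It does not depend on the apartment.
Since $[\xi'] \notin \Sigma_s(x,\tau)$, we have $U_{\xi'}(x,s) \neq U_{\xi'}(x,s+)$.
So some affine root with value $s$ at $x$ is not constant on the line.
As $y$ is close to $x$, it follows that $n(y)<n(x)$.
If $s(y,\rho') = s$, we repeat the construction.
This can happen only finitely many times.
\end{proof}

\subsection{Moving to a vertex}
Cut each apartment by the hyperplanes $a=0$ and $a=a'$, where $a$ and $a'$ are affine roots with different gradients.
This arrangement is locally finite and periodic.
Its barycentric subdivision is a $G$-invariant triangulation of $\BB$.
In this section, \emph{vertex} and \emph{simplex} refer to this triangulation.
There are finitely many orbits of vertices.
Hence the values of the affine roots at the vertices form a closed discrete subset $S \subset \R$.

As $y$ runs over an open simplex, the groups $K_y$ and $N_y$ are constant.
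So are the building $\Delta_y = N_y \backslash \partial\BB$ and the ordering of the numbers $0$ and $a(y)$.
Therefore, for a fixed $\tau' \in \Irr(N_y)$, the chain of sets $\Sigma_t(y,\tau')$ changes only by a reparametrization of $t$.
In particular, on the simplex, $s(y,\tau')$ is either zero or the restriction of a single affine root.

\begin{lem}\label{move2}
Let $\rho' \in \Irr(K_y)$ with $s(y,\rho')>0$.
There is a vertex $x$ with $K_y \subset K_x$ such that
$s(x,\rho) \leq s(y,\rho')$ for every irreducible constituent $\rho$ of $\Ind_{K_y}^{K_x}\rho'$.
\end{lem}
\begin{proof}
We may assume that $y$ is not a vertex.
Let $\tau'$ be a constituent of $\rho'|_{N_y}$.
Let $a$ be an affine root with $s(z,\tau') = a(z)$ for all $z$ in the open simplex containing $y$.
Choose a vertex $x$ of this simplex with $a(x) \leq a(y)$.
Then $K_y \subset K_x$ and $a(x) \geq 0$.
Take a line through $x$ and $y$, with $\xi$ the end beyond $y$ and $\xi'$ the end beyond $x$.

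Every $\rho$ in the statement contains $\tau'$, and the constituents of $\tau'|_{N_x}$ are conjugate.
So it suffices to find, for each $t_1>a(x)$, one such constituent $\tau$ with $s(x,\tau) \leq t_1$.

Choose $t_2$ with $a(x)<t_2<t_1$.
Take $z$ in the open segment $(x,y)$ so close to $x$ that
\[
a(z)<t_2, \qquad U_{\xi'}(x,t_1) \subset U_{\xi'}(z,t_2).
\]
On either side of $z$ there are points $z'$ of the segment with $a(z')<t_2$.
Since $N_{z'} = N_z$, the representation $\tau'$ at $z$ intertwines with $\tau'$ at $z'$.
Proposition \ref{pingpong} shows that $[\xi]$ and $[\xi']$ lie in $\Sigma_{t_2}(z,\tau')$.

It follows that some constituent $\tau$ of $\tau'|_{N_x}$ satisfies $[\xi'] \in \Sigma_{t_1}(x,\tau)$.
By Proposition \ref{compare} (1), we also have $[\xi] \in \Sigma_{t_1}(x,\tau)$.
Since $s(z,\tau') < t_1$, Proposition \ref{compare} (2) gives $s(x,\tau) \leq t_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{split}]
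The group $K$ lies in $K_x$ for some vertex $x$.
Inducing in stages, we reduce to the case of $I(x,\rho)$ with $x$ a vertex and $\rho \in \Irr(K_x)$.
Then $s(x,\rho) \in S \cup \{0\}$, so we can argue by induction on this number.

Suppose that it is positive.
Lemma \ref{move1} gives $I(x,\rho) \cong I(y,\rho')$ with $s(y,\rho')<s(x,\rho)$.
If $(y,\rho')$ is stable, we are done.
Otherwise Lemma \ref{move2} writes $I(y,\rho')$ as a finite sum of representations $I(x',\rho_j)$,
where $x'$ is a vertex and $s(x',\rho_j)<s(x,\rho)$.
The induction hypothesis applies to each of them.
\end{proof}

\section{Proof of Theorem \ref{typical}}\label{sec.typical}
Let $e$ be the idempotent of the Bernstein center attached to a component $\s$ (see \cite{Be}).
For an irreducible representation $\tau$ of a compact open subgroup, let $e_\tau \in C_c^\infty(G)$ be the corresponding idempotent.

\begin{lem}\label{grading}
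Let $V$ be a representation of $G$, let $\xi \in \partial\BB$, and let $M$ be a Levi subgroup of $P_\xi$.
Let $\nu \colon M \to \R$ be a continuous homomorphism.
Suppose that the Jacquet module $V_{U_\xi}$ has an $\R$-grading such that each $m \in M$ raises degrees by $\nu(m)$.
Then the endomorphism of $V_{U_\xi}$ induced by $e$ preserves the grading.
\end{lem}
\begin{proof}
By the uniqueness of cuspidal support,
the summands $(eV)_{U_\xi}$ and $((1-e)V)_{U_\xi}$ lie in disjoint sets of Bernstein components of $M$.
For $c \in \R$, let $D_c$ act in degree $j$ by $\exp(\sqrt{-1}\,cj)$.
It is an isomorphism between $V_{U_\xi}$ and an unramified twist of $V_{U_\xi}$.
Bernstein components are invariant under such twists, so $D_c$ preserves both summands.
As $c$ is arbitrary, both summands are graded.
\end{proof}

\begin{prop}\label{support}
If $(x,\tau)$ is stable, then $f = e * e_\tau$ is supported in $K_x$.
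\end{prop}
\begin{proof}
Multiplication by an unramified character of $G$ commutes with $e$, so $f$ is supported in $G^1$.
It remains to show that $f(g) \neq 0$ implies $gx=x$.
We use descending induction on the dimension of the facet of $x$.
Note that $f = e_\tau * f * e_\tau$.
Also $f(g^{-1}) = \overline{f(g)}$, since $e$ acts on $C_c^\infty(G)$ as an orthogonal projection.

Suppose that $f(g) \neq 0$ and $y = gx \neq x$.
Then $\tau$ intertwines with the conjugate $g\tau \in \Irr(N_y)$, which is also stable.
We first claim that the segment $[x,y]$ begins inside the facet of $x$.

Suppose not, and take $z \neq x$ on the segment, close to $x$.
Its facet has larger dimension, and $N_x \subset N_z \subset K_z \subset K_x$.
The function $f$ is the sum of the functions $e_\eta * f$, where $\eta$ runs over the irreducible representations of $N_z$ containing $\tau$.
Choose $\eta$ with $(e_\eta * f)(g) \neq 0$.
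Then $\eta$ intertwines with $g\tau$.

By Proposition \ref{pingpong}, the direction of $x$ lies in $\Sigma_{0+}(y,g\tau)$.
By stability it has an antipode $[\xi]$ in that set.
Lemma \ref{step} shows that $[\xi]$ lies in both $\Sigma_{0+}(x,\tau)$ and $\Sigma_{0+}(z,\eta)$.
Let $[\xi'] \in \Sigma_{0+}(x,\tau)$ be an antipode of $[\xi]$.
By (B5), we also have $[\xi'] \in \Sigma_{0+}(z,\eta)$.
Hence $(z,\eta)$ is stable, by Proposition \ref{compare} (2).
By induction, $e_\eta * f = (e * e_\eta) * e_\tau$ is supported in $K_x$.
This contradiction proves the claim.
Applying the claim to $g^{-1}$, we see that $[y,x]$ begins inside the facet of $y$.

Now choose $g$ in the support of $f$ so that $d = d(x,y)$ is maximal, and suppose that $d>0$.
Let $V = C_c^\infty(G) * e_\tau$, with $G$ acting by left translation.
We have $V = \bigoplus_{z \in Gx} V_z$, where $V_z$ consists of the functions supported on $\{h \mid hx=z\}$.
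Write $v_z$ for the components of $v \in V$.
Let $E$ be the span of the $N_x$-translates of $f$.
Then $E \subset eV_x$, and $v_z=0$ for $v \in E$ whenever $d(x,z)>d$.

As a representation of $N_y$, the space $V_y$ is a sum of conjugates of $\tau$.
Choose an $N_y$-equivariant map $\mathrm{pr}$ from $V_y$ onto such a conjugate $\tau'$, in such a way that
\[
Y = \{\mathrm{pr}(v_y) \mid v \in E\} \neq 0.
\]
Then $\tau$ and $\tau'$ intertwine.
As above, there is $[\xi] \in \Sigma_{0+}(y,\tau')$ such that the ray from $x$ to $\xi$ passes through $y$.
Extend this ray to a line, with other end $\xi'$.
The space $Y$ is invariant under $P_{\xi'} \cap N_y \subset N_x \cap N_y$.
By Lemma \ref{AB}, it is not orthogonal to $(\tau')^{U_\xi(y,0+)}$.
So there is $v \in E$ such that the average of $v_y$ over $U_\xi(y,0+)$ is nonzero.

Near $y$, the line lies in the facet of $y$.
Hence every affine root which vanishes at $y$ is constant on the line.
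It follows that the stabilizer of $y$ in $U_\xi$ is exactly $U_\xi(y,0+)$.
Thus, for some $h$ with $hx=y$,
\[
\int_{U_\xi} v_y(uh)\,du = \int_{U_\xi(y,0+)} v_y(uh)\,du \neq 0.
\]
So $v_y$ has nonzero image in $V_{U_\xi}$.

Let $b$ be the Busemann function of $\xi$, normalized by $b(x)=0$ and $b(y)=d$.
It is invariant under $U_\xi$.
Hence $V_{U_\xi}$ has a grading in which the image of $V_z$ has degree $b(z)$, and this grading is as in Lemma \ref{grading}.
The only point $z$ with $d(x,z) \leq d$ and $b(z)=d$ is $y$.
So the image of $v$ has a nonzero component of degree $d$.
But $v \in eV_x$, so by Lemma \ref{grading} its image has degree zero.
This contradicts $d>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{typical}]
Let $\tau$ be a constituent of $\rho|_{N_x}$.
By Proposition \ref{support}, the idempotent $e$ preserves $C^\infty(K_x) * e_\tau \cong \Ind_{N_x}^{K_x}\tau$.
It commutes with $K_x$, and with all $K_x$-endomorphisms of this space, since these are right convolutions.
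So it acts by a scalar on each copy of $\rho$.
Such a copy generates a subrepresentation of $C_c^\infty(G)$ isomorphic to $I(x,\rho)$.
Hence every Bernstein idempotent acts on $I(x,\rho)$ by $0$ or $1$.
\end{proof}

\section{Proof of the newform theorems}\label{sec.newforms}
In this section, $F$ has characteristic zero.

\subsection{Degenerate Whittaker models}
The next theorem is due to Rodier \cite{Ro} for Whittaker models of split groups with $p$ large.
The general case is due to M{\oe}glin--Waldspurger \cite[Chapter I]{MW} for odd $p$, and to Varma \cite{Va} for $p=2$.

\begin{thm}\label{MW}
Let $\OO$ be a nilpotent orbit.
There are compact open subgroups $J_n$ and characters $\chi_n$ of $J_n$ with the following property.
If $\pi \in \Irr(G)$ has no model above $\OO$, then
\begin{equation}\label{eq.MW}
m(\pi,\chi_n) = \dim \Wh_\OO(\pi)
\end{equation}
for all $n$ larger than a bound depending on $\pi$.

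Suppose that $G$ is quasi-split and that $\OO$ is the regular orbit attached to $\psi$.
Then \eqref{eq.MW} applies to every $\pi$, and $\Wh_\OO(\pi) = \pi_{U,\psi}$.
Moreover, if $\overline{B}$ is a Borel subgroup opposite to $U$, one can arrange that
\begin{itemize}
\item $J_n = (J_n \cap U)(J_n \cap \overline{B})$, and $\chi_n(ub) = \psi(u)$ in this decomposition;
\item the groups $J_n \cap \overline{B}$ decrease to $\{1\}$.
\end{itemize}
\end{thm}

\begin{lem}\label{uniform}
The bound in Theorem \ref{MW} can be chosen uniformly for $\pi$ in a fixed component $\s$.
\end{lem}
\begin{proof}
By \cite[Section 3]{BDK}, the rational Grothendieck group of the finite length representations in $\s$
is spanned by finitely many families $\Ind_P^G(\sigma \otimes \chi)$.
Here $\sigma$ is a fixed irreducible representation of a Levi subgroup, and $\chi$ runs over its unramified characters.
The restriction of such a representation to a compact open subgroup does not depend on $\chi$.
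So the sequences $(m(\pi,\chi_n))_n$, for $\pi$ in $\s$, span a finite dimensional space.
The subspace spanned by those $\pi$ with no model above $\OO$ has a finite basis of eventually constant sequences.
Hence all its elements are constant from a common index onward.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nongeneric}]
Take $n$ beyond the bound of Lemma \ref{uniform}.
Apply Theorem \ref{main2} to $(J_n,\chi_n)$, and keep the summands which lie in $\s$.
The formula follows from Frobenius reciprocity.
\end{proof}

\subsection{The generic case}
Let $G$ be quasi-split, and let $\s$ contain a $\psi$-generic representation.
We use the uniqueness of Whittaker models \cite{Sh}, together with two results of Bushnell--Henniart \cite[Section 4]{BH}:
the representation $\Gamma_\s$ is finitely generated, and the natural map $\ZZ_\s \to \End_G(\Gamma_\s)$ is an isomorphism.

Put $\Pi_n = \ind_{J_n}^G\chi_n$, and let $e$ be the idempotent attached to $\s$.
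Let $\pi \in \Irr(G)$.
Since $\Gamma^\vee = \Ind_U^G\psi^{-1}$, for large $n$ we have
\begin{equation}\label{homs}
\dim\Hom_G(\Gamma,\pi) = \dim (\pi^\vee)_{U,\psi^{-1}} = m(\pi^\vee,\chi_n^{-1}) = m(\pi,\chi_n) = \dim \pi_{U,\psi}.
\end{equation}
The second equality is Theorem \ref{MW} for the complex conjugate of $\pi^\vee$.

\begin{prop}\label{GGcomp}
For all large $n$, we have $e\Pi_n \cong \Gamma_\s$.
\end{prop}
\begin{proof}
Let $W_n \in \Gamma$ be the function supported on $UJ_n$ with $W_n(uj) = \psi(u)\chi_n(j)$.
It defines a map $\Pi_n \to \Gamma$.
Since $W_n$ is a finite sum of translates of $W_{n+1}$ by elements of $J_n \cap \overline{B}$, the images of these maps increase with $n$.

The union of the images is $\Gamma$.
Indeed, for $W' \in \Ind_U^G\psi^{-1}$ and large $n$, the pairing of $W'$ with $W_n$ is a nonzero multiple of $W'(1)$.
So no nonzero $W'$ annihilates all translates of all the $W_n$.
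As $\Gamma_\s$ is finitely generated, the map $e\Pi_n \to \Gamma_\s$ is surjective for large $n$.

Take such an $n$ beyond the bound of Lemma \ref{uniform}, and let $X$ be the kernel.
It is finitely generated, by \cite{Be}.
Suppose that $X \neq 0$, and let $\pi$ be an irreducible quotient of $X$.
Then $\pi$ lies in $\s$, and there is an exact sequence
\[
0 \to \Hom_G(\Gamma_\s,\pi) \to \Hom_G(e\Pi_n,\pi) \to \Hom_G(X,\pi) \to \Ext^1_G(\Gamma_\s,\pi).
\]
The first two spaces have the same finite dimension, by \eqref{homs} and Lemma \ref{uniform}.
The last space is $\Ext^1_G(\pi^\vee,\Ind_U^G\psi^{-1})$.
It vanishes because the functor $V \mapsto V_{U,\psi^{-1}}$ is exact.
Hence $\Hom_G(X,\pi)=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{GGcomp} and Theorem \ref{main2}, the representation $\Gamma_\s$ is a finite direct sum of representations $\ind_{K_i}^G\rho_i$.
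Its endomorphism ring $\ZZ_\s$ is an integral domain, so there is exactly one summand.
This gives the pair $(K_\s,\rho_\s)$, and it proves (3).

By Frobenius reciprocity, $m(\pi,\rho_\s) = \dim\Hom_G(\Gamma_\s,\pi)$.
So (1) follows from \eqref{homs} and the uniqueness of Whittaker models.

Finally, let $\mu$ be the Plancherel measure.
For any pair $(K,\rho)$, the Plancherel formula for $e_\rho$ reads
\[
\lev(\rho) = \int m(\pi,\rho)\,d\mu(\pi).
\]
Both assertions of (2) follow from this formula and (1).
\end{proof}

\end{document}
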